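\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supt}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Mixing uniformly in the viscosity]{Quasilinear stochastic conservation laws: ergodicity, mixing uniformly in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behaviour of quasilinear convection-diffusion equations on the torus with additive noise, uniformly in the size $\nu\in[0,1]$ of the diffusion. In one dimension and for every nonlinear polynomial flux, convex or not, solutions synchronize in $L^1$ at an exponential rate independent of $\nu$ as soon as the two lowest frequencies are forced. For the Burgers equation the lowest frequency is enough. In any dimension and for nondegenerate polynomial fluxes of any degree, we prove existence and uniqueness of the invariant measure. If the noise is nondegenerate, we also obtain a polynomial mixing rate independent of $\nu$.
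\end{abstract}

\subjclass[2020]{60H15, 37A25, 35L65, 35R60}
\keywords{Quasilinear SPDEs, Burgers turbulence, invariant measure, exponential mixing, vanishing viscosity}
\maketitle

\section{Introduction}

This paper concerns the family of quasilinear equations
\begin{equation}\label{eq}
\begin{split}
\dif u+\diver(B(u))\,\dif t&=\nu\diver(A(u)\nabla u)\,\dif t+\dif W,\quad x\in\T^d,\ t\geq0,\\
u(0)&=u_0,
\end{split}
\end{equation}
indexed by the viscosity $\nu\in[0,1]$. The flux $B$ is a nondegenerate polynomial, the matrix $A$ is uniformly elliptic, and $W$ is a spatially regular Wiener process with zero mean in $x$. The assumptions are listed in Section 2.

In the convection-diffusion models behind \eqref{eq} the diffusion is usually much weaker than the convection. The best known example is the randomly forced Burgers equation, $d=1$, $B(u)=u^2/2$, $A=1$. For small $\nu$ it is a standard model of turbulence.

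For $\nu>0$ and Lipschitz fluxes, Hofmanov\'a and Zhang \cite{HZ} gave a direct proof of well-posedness for equations of this type, with multiplicative noise. The kinetic theory of \cite{DV10,DHV,GH} covers polynomial fluxes and $\nu=0$. In these works uniqueness comes from the fact that the $L^1$ distance between two solutions does not increase. We ask whether this distance tends to zero, and how fast. For fixed $\nu>0$ one can use the diffusion, as in \cite{Sinai,MR}, but the resulting bounds degenerate as $\nu\to0$. A rate independent of $\nu$ has to come from the nonlinearity.

For convex fluxes and $d=1$, the inviscid invariant measure was constructed by E, Khanin, Mazel and Sinai \cite{EKMS}. Exponential convergence to it was deduced in \cite{Bor18,IKZ} from the hyperbolicity of Lagrangian minimizers \cite{EKMS,BKh}. Mixing uniformly in $\nu$ is proved in \cite{Bor13,BKu}, at a rate much slower than exponential. A uniform exponential rate was obtained in \cite{KZZ} for a kicked Hamilton--Jacobi equation. To our knowledge it has remained open for the white-forced Burgers equation. Without convexity there are no minimizers, and the basic result is due to Debussche and Vovelle \cite{DV15} (see also \cite{CPa}). They prove existence of an invariant measure for fluxes of at most cubic growth, and uniqueness, without a rate, for fluxes of at most quadratic growth. A nondegenerate polynomial flux has degree at least $d+1$, so their uniqueness theorem applies to it only if $d=1$ and $B$ is quadratic.

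We prove two results, for solutions with a common spatial mean. The first is Theorem \ref{thm:exp}. If $d=1$, $B$ is any polynomial of degree at least two, and the two lowest frequencies are forced, then
\begin{equation*}
\E\|u(t)-\tilde u(t)\|_{L^1}\leq Ce^{-\gamma t}\min\{1,\|u_0-\tilde u_0\|_{L^1}\},\qquad t\geq1,
\end{equation*}
with $C,\gamma>0$ independent of $\nu\in[0,1]$ and of the data. For the Burgers equation forced on a set of frequencies, this estimate holds if and only if the frequencies have no common divisor greater than one. The second result is Theorem \ref{thm:d}. In every dimension, for every degree of $B$ and every $\nu\in[0,1]$, there is a unique invariant measure and solutions synchronize. If the noise is nondegenerate, mixing holds at a polynomial rate independent of $\nu$. We do not obtain an exponential rate for $d\geq2$, and we treat only additive noise.

The proof of the first result rests on the following observation. In one dimension the primitive of a linearized perturbation solves the same linear equation as the unforced solution $u$ itself. Suppose that the noise makes $u$ very large on an arc. The nonlinearity brings $u$ back to a fixed bound in unit time, whatever $\nu$ is. Hence $u$ is a barrier which pushes down every primitive supported in the arc, and Sturm's theorem on sign changes turns this into a loss of $L^1$ norm. Choosing the forcing among finitely many alternatives, according to the position of the perturbation, is in the spirit of \cite{BKh}.

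The second result uses the damped kinetic equation of \cite{BD,DV15,GH}. The new point is to use a different anisotropic damping on each dyadic range of values of $u$, which removes the restriction on the growth. The uniqueness argument by small noise goes back to \cite{DS,DV15}, and the rate comes from a Girsanov coupling of the type used in \cite{Hairer,KS}. For the related problem with multiplicative noise and Dirichlet conditions we refer to \cite{DZZ}.

\section{Mathematical framework}

\subsection{Notations}
Let $\T^d=\mr^d/\mathbb Z^d$ and let $\|\cdot\|_r$ be the norm of $L^r(\T^d)$. The spatial mean is conserved by \eqref{eq}, and our hypotheses are invariant under shifts of the argument of $A$ and $B$. We therefore work in
$$X=\Big\{u\in L^1(\T^d):\ \int u\,\dif x=0\Big\}.$$
A \emph{path} is a function $w\in C([0,T];C^2(\T^d)\cap X)$ with $w(0)=0$. We put $[w]_T=\sup_{t\leq T}\|w(t)\|_{C^2}$. Constants may depend on $d$, $A$, $B$ and the law of $W$, but never on $\nu$.

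\subsection{Hypotheses}
The following conditions are in force throughout.
\begin{itemize}
\item[(H1)] $B=(B_1,\dots,B_d)$ is a polynomial of degree $p$, and $B_1'',\dots,B_d''$ are linearly independent.
\item[(H2)] $A$ is smooth and symmetric, $A'$ is bounded, and $\delta\mathrm I\leq A\leq\delta^{-1}\mathrm I$ for some $\delta>0$.
\item[(H3)] $W=\sum_kg_k\beta_k$, where the $\beta_k$ are independent Brownian motions, $g_k\in C^\infty\cap X$, and $\sum_k\|g_k\|_{H^{r_0}}^2<\infty$ for some $r_0>2+d/2$.
\end{itemize}
For $d=1$, (H1) only says that $p\geq2$. In general it is satisfied by $B(u)=(u^2,\dots,u^{d+1})$.

Let $G^2=\sum_kg_k^2$, which is bounded, and let $\V$ be the linear span of the $g_k$. A \emph{control} is a path which is piecewise linear in time and takes values in $\V$. Controls belong to the Cameron--Martin space of $W$, so
\begin{equation}\label{support}
\p([W-\zeta]_T<\varepsilon)>0\quad\text{for every control $\zeta$ and every }\varepsilon>0.
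\end{equation}
For the rates we need one of the following conditions.
\begin{itemize}
\item[(N1)] $d=1$, and for all $y\neq y'$ in $\T$ there is $\phi\in\V$ with $\phi(y)\neq0$ and $\phi(y)^{p-1}>\phi(y')^{p-1}$.
\item[(N2)] For some $r_1$, every $g\in H^{r_1}\cap X$ can be written as $\sum_kc_kg_k$ with $\|c\|_{\ell^2}\leq C\|g\|_{H^{r_1}}$.
\end{itemize}
Condition (N2) holds if all frequencies are forced with polynomially decaying amplitudes.

To see what (N1) requires, suppose that $\V$ contains $\cos2\pi kx$ and $\sin2\pi kx$ for $k$ in a set $\mathcal K\subset\mathbb N$ with greatest common divisor $1$. If $p$ is even, (N1) holds with $\phi=\cos2\pi k(x-y)$ for a suitable $k\in\mathcal K$. If $p$ is odd, the same choice works unless $y'=y+1/2$. That case is covered if $\mathcal K$ contains an even number, by adding two such functions of opposite parity. Thus $\mathcal K=\{1,2\}$ always suffices, and $\mathcal K=\{1\}$ suffices for even $p$.

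\subsection{Solutions}
If $W$ is replaced by a path $w$, then $v=u-w$ solves
\begin{equation}\label{veq}
\partial_tv+\diver B(v+w)=\nu\diver\big(A(v+w)\nabla(v+w)\big),\qquad v(0)=u_0.
\end{equation}
We consider bounded solutions. They are weak solutions in $L^2(0,T;H^1)$ if $\nu>0$ and entropy solutions if $\nu=0$. The letters $u$ and $v$ are always related by $u=v+w$. We recall three standard facts.

\smallskip
\noindent(F1) If $u$ and $\tilde u$ are driven by $w$ and $w+\int_0^\cdot F\,\dif t$, then for every $\kappa\geq0$, in the sense of distributions,
\begin{equation}\label{L1}
\frac{\dif}{\dif t}\|u-\tilde u\|_1\leq-\kappa\|u-\tilde u\|_1+\|F-\kappa(u-\tilde u)\|_1.
\end{equation}
This is the usual $L^1$ estimate with a source, see the uniqueness proof in \cite{HZ} for $\nu>0$ and \cite{Kru} for $\nu=0$. In particular $\|u-\tilde u\|_1$ is nonincreasing if $F=0$.

\smallskip
\noindent(F2) If $\nu>0$ and $u_0,w$ are smooth, then the solution exists and is smooth as long as it is bounded \cite[Chapter V]{LSU}. Evaluating \eqref{veq} at an extremum of $v$ gives
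\begin{equation}\label{sup}
\frac{\dif}{\dif t}\|v\|_\infty\leq C\big(1+\|v\|_\infty+[w]_T\big)^{p-1}[w]_T.
\end{equation}

\smallskip
\noindent(F3) Let $u_0^n\to u_0$ in $L^1$, $[w^n-w]_T\to0$ and $\nu_n\to\nu\in[0,1]$. If the corresponding solutions are uniformly bounded, they converge to the solution with data $(u_0,w,\nu)$ in $L^1((0,T)\times\T^d)$, and weakly at each time. This follows from the energy estimate and uniqueness. For $\nu=0$ one uses uniqueness of measure-valued entropy solutions, proved by doubling of variables \cite{Kru,DiP}.

\smallskip
For $\nu>0$ and bounded $u_0$, these facts solve \eqref{eq} pathwise until $\|u\|_\infty$ blows up. It\^o's formula \cite[Proposition A.1]{DHV} bounds all $L^r$ norms, $r<\infty$, on finite time intervals, since the flux does not contribute. The $L^\infty$ estimate for linear equations \cite[Section III.7]{LSU} then excludes blow-up. Applied to $\int(1+u^2)^{(r+1)/2}\dif x$ with $r\geq2$, It\^o's formula also gives
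\begin{equation}\label{diss}
\E\int_0^T\!\!\int(1+|u|)^{r-1}\nu A(u)\nabla u\cdot\nabla u\leq C_r\Big(1+\|u_0\|_{r+1}^{r+1}+\E\int_0^T\!\!\int(1+|u|)^{r-1}\Big).
\end{equation}

As $\nu\to0$ these solutions converge in $L^1(\Omega\times(0,T)\times\T^d)$ to the kinetic solution of the inviscid equation, which has continuous trajectories in $L^1$. This is proved in \cite{DV10} for $A=\mathrm I$. The proof applies under (H2), because the viscous term enters only through \eqref{diss} and a term which vanishes in distributions. By (F3), the kinetic solution is the pathwise entropy solution on any event on which the viscous solutions are uniformly bounded.

For every $\nu\in[0,1]$ the solution map is almost surely an $L^1$ contraction. It therefore extends to all $u_0\in X$ and defines a Feller Markov process.

\begin{definition}
The transition semigroup of \eqref{eq} is $P^\nu_t\Phi(u_0)=\E\Phi(u(t))$, $u_0\in X$. A probability measure $\mu$ on $X$ is invariant if $\int P_t^\nu\Phi\,\dif\mu=\int\Phi\,\dif\mu$ for all $t\geq 0$ and $\Phi\in C_b(X)$.
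\end{definition}

\section{Exponential mixing in one dimension}

In this section $d=1$ and $B'(z)=cz^{p-1}+O(1+|z|^{p-2})$. After the reflection $x\mapsto-x$, which preserves (N1), we may assume $c>0$. Put $a=\nu A$. Uniformly in $\nu$,
\begin{equation}\label{abounds}
0\leq a\leq C,\qquad|a'|\leq C,\qquad|a'|^2\leq Ca.
\end{equation}
We start with a bound which forgets the initial condition.

\begin{proposition}\label{prop:univ}
There is $C_0\geq1$ such that for all $\nu\in[0,1]$, $u_0\in X$, all paths $w$ and $0<t\leq T$,
\begin{equation}\label{univ}
\|u(t)\|_\infty\leq C_0\Big(1+[w]_T+\min\big\{\|u_0\|_\infty,\,t^{-1/(p-1)}\big\}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By (F1)--(F3) it is enough to treat $\nu>0$ and smooth $u_0,w$. We use a Bernstein-type argument. Let $h$ be the primitive of $v$ with zero mean. Then
$$h_t=-B(u)+\int B(u)\,\dif x+a(u)u_x,\qquad\|h\|_\infty\leq V:=\|v\|_\infty.$$
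For $\lambda\in(0,1/4)$ and $s=\pm1$ set
$$F_s=sv-\lambda s^ph,\qquad N(t)=\max_{s,x}F_s(t,x).$$
The function $N$ is locally Lipschitz and $(1-\lambda)V\leq N\leq(1+\lambda)V$. At a maximum point $(s,x)$ we have
$$sv\geq(1-2\lambda)V,\qquad sv_x=\lambda s^pv,\qquad sv_{xx}\leq\lambda^2V.$$
Hence, at this point,
$$\partial_tF_s=-\lambda s^p\Big(B'(u)v-B(u)+\int B(u)\,\dif x\Big)+\mathcal R,$$
where
$$\mathcal R=-sB'(u)w_x+sa(u)(v_{xx}+w_{xx})+sa'(u)u_x^2-\lambda s^pa(u)u_x.$$

Suppose that $1+[w]_T\leq\eta V$ with $\eta\in(0,1)$. Then $|u_x|\leq(\lambda+\eta)V$, and \eqref{abounds} and $p\geq2$ give $\mathcal R\leq C(\lambda^2+\eta)V^p$. Moreover,
$$s^p\Big(B'(u)v-B(u)+\int B(u)\,\dif x\Big)\geq c\,\frac{p-1}{p}|v|^p+\frac cp\,s^p\!\int v^p\,\dif x-C\eta V^p.$$
The middle term on the right is nonnegative if $p$ is even, and at least $-cV^p/p$ if $p\geq3$ is odd. In both cases the first two terms add up to at least $cV^p/4$ when $\lambda$ is small. Thus
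$$\partial_tF_s\leq\big(-c\lambda/4+C\lambda^2+C\eta\big)V^p.$$
Fix first $\lambda$ and then $\eta$ small enough. We obtain $N'\leq-c'N^p$, with $c'>0$, for almost every $t$ such that $N(t)\geq2\eta^{-1}(1+[w]_T)$. This implies \eqref{univ}.
\end{proof}

Until Theorem \ref{thm:exp} we assume that $\nu>0$ and that $u_0$ and $w$ are smooth. The derivative $\J_t$ of the map $u_0\mapsto u(t)$ is the solution operator of
\begin{equation}\label{tangent}
f_t+(B'(u)f)_x=(a(u)f)_{xx}.
\end{equation}
It has a smooth nonnegative kernel and preserves mass. We shall use Sturm's theorem \cite{Mat,Ang}: for a linear uniformly parabolic equation on $\T$ with smooth coefficients, the number of sign changes of a solution does not increase in time.

\begin{definition}
A closed arc $I\subset\T$ is \emph{merging} if for every $R\geq1$ there are $T,\varepsilon,\kappa>0$ and a control $\zeta$ such that
$$\|\J_T(f-g)\|_1\leq2-\kappa$$
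whenever $\nu\in(0,1]$, $u_0\in X$, $\|u_0\|_\infty\leq R$, $[w-\zeta]_T<\varepsilon$, and $f,g$ are probability densities supported in $I$.
\end{definition}

Two elementary remarks will be used twice. First, if two probability densities $f,g$ each give mass at least $1/2$ to an arc $I'$, then
\begin{equation}\label{half}
f-g=\tfrac12(f_1-g_1)+e,\qquad\|e\|_1\leq1,
\end{equation}
where $f_1,g_1$ are probability densities supported in $I'$.

Second, for $\phi\in\V$ and $M\geq2R$ consider the kick
\begin{equation}\label{kick}
\zeta(t)=M\min\{t/t_0,1\}\,\phi,\qquad t_0=M^{-p}.
\end{equation}
If $[w-\zeta]_T\leq1$, the right side of \eqref{sup} is at most $C_\phi M^p$ as long as $\|v\|_\infty\leq M$. Here $C_\phi\geq1$ does not depend on $R$ or $M$. Therefore, if $\|u_0\|_\infty\leq R$,
\begin{equation}\label{kickest}
\|u(t)-M\phi\|_\infty\leq R+1+C_\phi M^pt\qquad\text{for }t_0\leq t\leq M^{1-p}/(2C_\phi).
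\end{equation}
Also $|B'(u)|\leq CM^{p-1}$ on $[0,M^{1-p}/(2C_\phi)]$.

The next proposition is the key step.

\begin{proposition}\label{prop:base}
If some $\phi\in\V$ is strictly positive on the closed arc $I$, then $I$ is merging.
\end{proposition}

\begin{proof}
We may assume that $|\phi|\leq1$ and that $\phi\geq2\theta>0$ on a closed arc $I'$ containing $I$ in its interior. We use the control \eqref{kick} and $T=t_0+1$. We first choose $M$ large and then $\varepsilon\leq1/2$ small.

Take a smooth function $\chi$ with $\ind_I\leq\chi\leq\ind_{I'}$. If $f$ is a probability density supported in $I$, then \eqref{tangent} gives
$$\int\chi\,\J_{t_0}f\,\dif x\geq1-CM^{p-1}t_0\geq\tfrac12$$
for large $M$. By \eqref{kickest} we also have, for large $M$,
\begin{equation}\label{high}
|u(t_0)|\leq2M\ \text{ on }\T,\qquad u(t_0)\geq\theta M\ \text{ on }I'.
\end{equation}

Now restart the equation at time $t_0$, keeping the same notation. The new initial condition satisfies \eqref{high} and the new path satisfies $[w]_1\leq2\varepsilon$. By \eqref{half} it suffices to find $\kappa>0$ such that
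\begin{equation}\label{dirac}
\|\J_1(\delta_y-\delta_{y'})\|_1\leq2-2\kappa\quad\text{for all $y,y'$ in the interior of }I'.
\end{equation}
Consider the operator
$$L\psi=\psi_t+B'(u)\psi_x-(a(u)\psi_x)_x.$$
It satisfies the maximum principle. If $L\psi=0$, then $\psi_x$ solves \eqref{tangent}.

By Proposition \ref{prop:univ}, $|u|+|v|\leq C_M$ on $[0,1]\times\T$, whereas $\|v(1)\|_\infty\leq4C_0$ independently of $M$. Equation \eqref{veq} reads
$$Lv=-B'(u)w_x+a'(u)(v_x+w_x)w_x+a(u)w_{xx}.$$
By \eqref{abounds} it follows that $|Lv|\leq C_M\varepsilon(1+a(u)v_x^2)$. Put $Z=v+\sqrt\varepsilon\,(t-v^2)$. Then
$$LZ=(1-2\sqrt\varepsilon\,v)Lv+\sqrt\varepsilon\,\big(1+2a(u)v_x^2\big).$$
For $\varepsilon$ small, depending on $M$ but not on $\nu$, we obtain $LZ\geq0$ and $|Z-v|\leq1$. By \eqref{high},
$$Z(0)+3M\geq\big((3+\theta)M-1\big)\ind_{I'}.$$
Hence every smooth solution of $L\psi=0$ with $0\leq\psi(0)\leq\ind_{I'}$ satisfies
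$$0\leq\psi(1)\leq\frac{3M+4C_0+1}{(3+\theta)M-1}=:1-\kappa.$$
We have $\kappa>0$ provided $M$ was chosen with $\theta M>4C_0+2$.

Given $y<y'$ in the interior of $I'$, let $\psi(0)$ increase from $0$ to $1$ near $y$, decrease back to $0$ near $y'$, and be locally constant elsewhere. Then $\psi_x(0)$ has two sign changes, so $\psi_x(1)$ has at most two. Consequently
$$\|\psi_x(1)\|_1=2\big(\max\psi(1)-\min\psi(1)\big)\leq2-2\kappa.$$
Letting $\psi_x(0)$ tend to $\delta_y-\delta_{y'}$ proves \eqref{dirac}.
\end{proof}

Longer arcs are first shortened by successive kicks, each much larger than the previous ones.

\begin{proposition}\label{prop:arcs}
Under (N1), every closed arc of length at most $3/4$ is merging.
\end{proposition}

\begin{proof}
The elements of $\V$ have no common zero. By compactness and Proposition \ref{prop:base}, all arcs of length at most some $\ell_0\in(0,1/4)$ are merging.

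Consider the arcs $I=[y_1,y_2]$ with $\ell_0\leq y_2-y_1\leq3/4$. By (N1) and compactness there are $\theta,\rho>0$ and finitely many pairs $(\phi,s)\in\V\times\mr$ such that, for each such arc, one of the pairs satisfies
$$c\phi^{p-1}\geq s+2\theta\ \text{ on }[y_1-\rho,y_1+\rho],\qquad c\phi^{p-1}\leq s-2\theta\ \text{ on }[y_2-\rho,y_2+\rho].$$
Apply the kick \eqref{kick} with this $\phi$ until the time $t_1=\tau M^{1-p}$. By \eqref{kickest} we can fix a small $\tau>0$, independent of $I$ and $R$, such that for all sufficiently large $M$, depending on $R$,
\begin{equation}\label{speed}
\big|M^{1-p}B'(u)-c\phi^{p-1}\big|\leq\theta\quad\text{on }[t_0,t_1]\times\T.
\end{equation}
We also require $(|s|+2\theta)\tau\leq\rho$ and $2\theta\tau\leq\ell_0$.

Let $\chi_1,\chi_2$ be smooth monotone functions on $\mr$, where $\chi_1$ passes from $0$ to $1$ on $[y_1-\theta\tau/2,y_1]$ and $\chi_2$ passes from $1$ to $0$ on $[y_2,y_2+\theta\tau/2]$. The function
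$$\chi(t,x)=\chi_1\big(x-(s+\theta)M^{p-1}t\big)\,\chi_2\big(x-(s-\theta)M^{p-1}t\big)$$
is supported in an interval of length less than $1$, so we regard it as a function on $\T$. We have $\chi(0)=1$ on $I$. The function $\chi(t_1)$ is supported in an arc $I'$ of length $|I|-\theta\tau$, which does not depend on $R$ or $M$.

By \eqref{speed}, $\chi_t+B'(u)\chi_x\geq0$ on $[t_0,t_1]$. On $[0,t_0]$ this quantity is at least $-CM^{p-1}$. Also $|a(u)\chi_{xx}|\leq C$. Hence, for every probability density $f$ supported in $I$ and large $M$,
$$\int_{I'}\J_{t_1}f\,\dif x\geq1-CM^{p-1}t_0-Ct_1\geq\tfrac12.$$
Moreover $\|u(t_1)\|_\infty\leq R':=CM$.

Suppose that $I'$ is merging. Follow the kick by the control associated with $I'$ and $R'$, and halve the corresponding $\varepsilon$, which we may assume to be at most $1$. By \eqref{half}, $I$ is merging, with $\kappa$ replaced by $\kappa/2$. Since $\theta\tau$ is fixed, finitely many such steps prove the proposition.
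\end{proof}

\begin{theorem}\label{thm:exp}
Let $d=1$ and assume (N1). There are $C,\gamma>0$ such that for all $\nu\in[0,1]$ and all $u_0,\tilde u_0\in X$ the solutions of \eqref{eq} satisfy
\begin{align}
\E\|u(t)-\tilde u(t)\|_1&\leq Ce^{-\gamma t}\|u_0-\tilde u_0\|_1,&&t\geq0,\label{exp1}\\
\E\|u(t)-\tilde u(t)\|_1&\leq Ce^{-\gamma t},&&t\geq1.\label{exp2}
\end{align}
There is a unique invariant measure $\mu_\nu$, and every $1$-Lipschitz function $\Phi:X\to\mr$ satisfies
\begin{equation}\label{exp3}
\sup_{\nu\in[0,1]}\ \sup_{u_0\in X}\Big|P_t^\nu\Phi(u_0)-\int\Phi\,\dif\mu_\nu\Big|\leq Ce^{-\gamma t},\qquad t\geq1.
\end{equation}
\end{theorem}

\begin{proof}
Let $R=3C_0$, and let $I_1,\dots,I_4$ be the complements of four disjoint open arcs of length $1/4$. Proposition \ref{prop:arcs} provides $T_i,\varepsilon_i,\kappa_i,\zeta_i$. Set
$$T=\max_iT_i,\qquad\kappa=\min_i\kappa_i,\qquad\pi_1=\min_i\p([W-\zeta_i]_{T_i}<\varepsilon_i).$$
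By \eqref{support}, $\pi_1>0$.

Assume first that $u_0,\tilde u_0$ are smooth and bounded by $R$. Put $f=u_0-\tilde u_0$ and $D=\|f\|_1$, and choose $i$ with $\int_{\T\setminus I_i}|f|\leq D/4$. Since $f^+$ and $f^-$ both have mass $D/2$, each has mass at least $D/4$ in $I_i$. Thus
$$f=\tfrac D4(f_1-g_1)+e,\qquad\|e\|_1\leq D/2,$$
with probability densities $f_1,g_1$ supported in $I_i$.

Let $\nu>0$ and let $w$ be smooth with $[w-\zeta_i]_{T_i}<\varepsilon_i$. At every initial condition on the segment from $\tilde u_0$ to $u_0$ we have $\|\J_{T_i}f\|_1\leq(1-\kappa/4)D$. Integrating along the segment and using (F1) gives
\begin{equation}\label{step}
\|u(T)-\tilde u(T)\|_1\leq(1-\kappa/4)\|u_0-\tilde u_0\|_1.
\end{equation}

For general data bounded by $R$, mollify them and pass to a subsequence along which $i$ is constant. This index depends only on the data. By Proposition \ref{prop:univ}, (F3) and weak lower semicontinuity of the norm, \eqref{step} holds for all $\nu\in[0,1]$ and all paths with $[w-\zeta_i]_{T_i}<\varepsilon_i$. For other paths the distance does not increase. Hence
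$$\E\|u(T)-\tilde u(T)\|_1\leq(1-\pi_1\kappa/4)\|u_0-\tilde u_0\|_1.$$

For arbitrary data in $X$, Proposition \ref{prop:univ} shows that $u(1)$ and $\tilde u(1)$ are bounded by $R$ on the event $\{[W]_1\leq1\}$. This event has probability $\pi_0>0$. By the independence of the increments of $W$,
$$\E\|u(T+1)-\tilde u(T+1)\|_1\leq(1-\pi_0\pi_1\kappa/4)\|u_0-\tilde u_0\|_1.$$
Iteration gives \eqref{exp1}. By \eqref{univ}, $\E\|u(1)\|_1\leq C$ for all $u_0$, so \eqref{exp2} follows.

The same bound shows that every invariant measure has a finite first moment. By \eqref{exp1}, for large $t$ the dual of $P^\nu_t$ is a strict contraction of the complete space of such measures with the Wasserstein distance. Its fixed point is the unique invariant measure. Integrating \eqref{exp2} with respect to $\mu_\nu(\dif\tilde u_0)$ gives \eqref{exp3}.
\end{proof}

\begin{remark}
For the Burgers equation forced on a set of frequencies, the condition on their greatest common divisor is necessary for \eqref{exp1}. Indeed, let $\nu=0$ and suppose that all $g_k$ have period $1/n$ with $n\geq2$. By the Lax--Oleinik formula \cite{EKMS}, the solution with initial condition $\varepsilon F'$ is the derivative of
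$$h^\varepsilon(t,x)=\min_y\{\varepsilon F(y)+\mathcal A_t(y,x)\},$$
where the action satisfies $\mathcal A_t(y+1/n,x+1/n)=\mathcal A_t(y,x)$. For $\varepsilon=0$ and almost every $x$ the minimizer $Y$ is unique, and then $h^\varepsilon-h^0=\varepsilon F(Y)+o(\varepsilon)$. Comparing the points $x$ and $x+1/n$ gives
$$\liminf_{\varepsilon\downarrow0}\varepsilon^{-1}\|h_x^\varepsilon(t)-h_x^0(t)\|_1\geq|F(Y+1/n)-F(Y)|.$$
The sum of the right sides for $F=\cos2\pi x$ and $F=\sin2\pi x$ is at least $|e^{2\pi i/n}-1|$, for every $t$. By Fatou's lemma this contradicts \eqref{exp1}.
\end{remark}

\section{Existence, uniqueness and mixing in any dimension}

Let $D_zf=f(\cdot+z)-f$ for $z\in\mr^d$, and put $\alpha=1/(4p)$. The following estimate takes the place of Proposition \ref{prop:univ}.

\begin{proposition}\label{prop:avg}
For every $r\geq2$ there is $C_r$ such that for all $\nu\in[0,1]$, bounded $u_0\in X$, $T\geq1$ and $z\neq0$,
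\begin{equation}\label{avg}
\E\int_0^T\Big(\|u\|_r^r+|z|^{-\alpha}\|D_zu\|_r^r\Big)\dif t\leq C_r\big(T+\|u_0\|_{r+1}^{r+1}\big).
\end{equation}
\end{proposition}

\begin{proof}
By Fatou's lemma we may assume $\nu>0$.

\emph{Step 1: dyadic ranges.} Let $K$ run over $1,2,4,\dots$. For $K\geq2$ put $\varphi_K(\xi)=K^{-1}\varphi(|\xi|/K)$, where $0\leq\varphi\in C_c^\infty(1/2,4)$ equals $1$ on $[3/4,2]$. Let $0\leq\varphi_1\in C_c^\infty(-4,4)$ equal $1$ on $[-2,2]$. The functions $\Theta_K(y)=\int_0^y\varphi_K$ are bounded uniformly in $K$.

If $K\geq2$ and $K\leq\max\{|y|,|y'|\}\leq2K$, or if $K=1$ and this maximum is at most $2$, then $|\Theta_K(y)-\Theta_K(y')|\geq|y-y'|/(16K)$. Therefore
\begin{equation}\label{dyadic}
|D_zu|^r\leq C\sum_KK^r|D_z\Theta_K(u)|^2.
\end{equation}

Fix $K$. For $K\geq2$ let $\chi=\ind_{u>\xi}-\ind_{0>\xi}$ and $E_K(t)=\{|u(t)|\geq K/2\}$. For $K=1$ let $\chi=\ind_{u>\xi}$ and $E_1(t)=\T^d$. For $\xi\in\supt\varphi_K$ we have $|\chi|\leq\ind_{E_K}$, and It\^o's formula gives the kinetic equation
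\begin{equation}\label{kinetic}
\dif\chi+\mathcal L_\xi\chi\,\dif t=\partial_\xi q\,\dif t-\sum_kg_k\partial_\xi\chi\,\dif\beta_k,
\end{equation}
where
$$\mathcal L_\xi=B'(\xi)\cdot\nabla-\nu A(\xi):\nabla^2,\qquad q=\big(\nu A(u)\nabla u\cdot\nabla u-\tfrac12G^2\big)\delta_{u=\xi}.$$

\emph{Step 2: the damping.} Write $B'(\xi)=\sum_{j=0}^{p-1}b_j\xi^j$. By (H1), the vectors $b_1,\dots,b_{p-1}$ span $\mr^d$. Define a norm and a symmetric positive definite matrix $Q_K$ by
$$|n|_K^2=|Q_Kn|^2=\sum_{j\geq1}K^{2j}(b_j\cdot n)^2.$$
With constants independent of $K$,
\begin{equation}\label{QK}
|n|\leq CK^{-1}|n|_K,\qquad|Q_K^{-1}z|\leq C|z|/K,\qquad|Q_K^{-1}B''(\xi)|\leq C\quad(|\xi|\leq4K).
\end{equation}

For $\tau\in\mr$, the function $\tau+B'(\xi)\cdot n$ is a polynomial in $\xi/K$ of degree less than $p$, and its coefficient vector has length at least $|n|_K$. The sublevel set estimate for polynomials (Remez' inequality) gives
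$$\big|\{|\xi|\leq4K:\ |\tau+B'(\xi)\cdot n|\leq\lambda\}\big|\leq CK(\lambda/|n|_K)^{1/p},\qquad\lambda>0,\ n\neq0.$$
Summing over dyadic multiples of $\lambda$, we get
\begin{equation}\label{sublevel}
\int\varphi_K(\xi)\frac{\lambda^2}{\lambda^2+|\tau+B'(\xi)\cdot n|^2}\,\dif\xi\leq C(\lambda/|n|_K)^{1/p}.
\end{equation}

Let $\Lambda$ be the Fourier multiplier with symbol $\lambda=1+|n|_K^{3/4}$, $n\in2\pi\mathbb Z^d$. For $n\neq0$, $|n|_K$ is bounded below, so $\lambda$ is comparable to $|n|_K^{3/4}$. Put $S_\xi(t)=e^{-t(\mathcal L_\xi+\Lambda)}$. Add $\Lambda\chi\,\dif t$ to both sides of \eqref{kinetic} and apply Duhamel's formula to each Fourier coefficient. Up to an additive constant, $\Theta_K(u(t))=U_0+U_1+U_2+U_3$, where
\begin{align*}
U_0&=\int\varphi_KS_\xi(t)\chi(0)\,\dif\xi,\\
U_1&=\int_0^t\!\!\int\varphi_KS_\xi(t-s)\Lambda\chi(s)\,\dif\xi\,\dif s,\\
U_2&=\sum_k\int_0^t\!\!\int\partial_\xi[\varphi_KS_\xi(t-s)]\big(g_k\chi(s)\big)\,\dif\xi\,\dif\beta_k(s),\\
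U_3&=-\int_0^t\!\!\int\partial_\xi[\varphi_KS_\xi(t-s)]\,q(s,\cdot,\dif\xi)\,\dif s.
\end{align*}

\emph{Step 3: the terms $U_0,U_1,U_2$.} Fix $n\neq0$, denote the $n$-th Fourier coefficient by a hat, and write $\langle F\rangle=K^{-1}\int_{\supt\varphi_K}F\,\dif\xi$. The symbol of $S_\xi(t)$ has modulus at most $e^{-t\lambda}$, so
$$\int_0^T|\hat U_0|^2\dif t\leq C|n|_K^{-3/4}\langle|\hat\chi(0)|^2\rangle.$$
For $U_1$, extend $\chi$ by zero outside $[0,T]$ and take the Fourier transform in time. The resulting multiplier is
$$\frac{\lambda}{\lambda+\nu A(\xi)n\cdot n+i(\tau+B'(\xi)\cdot n)}.$$
The Cauchy--Schwarz inequality in $\xi$, \eqref{sublevel} and Plancherel's theorem yield
$$\int_0^T|\hat U_1|^2\dif t\leq C|n|_K^{-\alpha}\int_0^T\langle|\hat\chi|^2\rangle\,\dif t.$$
Next,
\begin{equation}\label{dS}
\partial_\xi S_\xi(t)=-t\big(B''(\xi)\cdot\nabla-\nu A'(\xi):\nabla^2\big)S_\xi(t).
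\end{equation}
By (H2) and \eqref{QK}, the symbol of $\partial_\xi[\varphi_KS_\xi(t)]$ is bounded by $CK^{-1}(1+t|n|_K)e^{-t\lambda}$. Since $\lambda^{-1}+|n|_K^2\lambda^{-3}\leq C|n|_K^{-1/4}$, It\^o's isometry gives
$$\E\int_0^T|\hat U_2|^2\dif t\leq C|n|_K^{-1/4}\sum_k\E\int_0^T\langle|\widehat{g_k\chi}|^2\rangle\,\dif t.$$
Multiply these three bounds by $|e^{in\cdot z}-1|^2\leq C(|z|/K)^\alpha|n|_K^\alpha$ and sum over $n$. Since $G$ is bounded, we obtain
\begin{equation}\label{U012}
\E\int_0^T\|D_z(U_0+U_1+U_2)\|_2^2\,\dif t\leq C\Big(\frac{|z|}K\Big)^\alpha\Big(|E_K(0)|+\E\int_0^T|E_K(t)|\,\dif t\Big).
\end{equation}

\emph{Step 4: the term $U_3$.} The operator $e^te^{-t\Lambda}$ is convolution with the law of $t^{4/3}Q_KY$, where $Y$ is an isotropic $3/4$-stable random vector. The density of $Y$ has an integrable gradient. Hence, in the operator norm on $L^1$,
$$\|y\cdot\nabla e^{-t\Lambda}\|\leq Ce^{-t}t^{-4/3}|Q_K^{-1}y|,\qquad y\in\mr^d.$$
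By \eqref{QK} this implies, for $|\xi|\leq4K$,
$$\|D_ze^{-t\Lambda/2}\|\leq Ce^{-t/2}\min\{1,t^{-4/3}|z|/K\},\qquad\|tB''(\xi)\cdot\nabla e^{-t\Lambda/2}\|\leq Ct^{-1/3}.$$
The operator $e^{-t\mathcal L_\xi}$ is convolution with a Gaussian law, and (H2) gives $\|t\nu\nabla^2e^{-t\mathcal L_\xi}\|\leq C$. All these operators commute, so \eqref{dS} yields
$$\|D_z\partial_\xi[\varphi_KS_\xi(t)]\|\leq CK^{-1}(|z|/K)^\alpha\,e^{-t/2}\,t^{-4\alpha/3}(1+t^{-1/3}).$$
The right side is integrable in $t$ because $\alpha\leq1/8$. Therefore
\begin{equation}\label{U3}
\E\int_0^T\|D_zU_3\|_1\dif t\leq\frac CK\Big(\frac{|z|}K\Big)^\alpha\,\E\int_0^T\!\!\int_{E_K(t)}\big(\nu A(u)\nabla u\cdot\nabla u+G^2\big)\dif x\,\dif t.
\end{equation}

\emph{Step 5: summation.} Since $\Theta_K$ is bounded,
$$|D_z\Theta_K(u)|^2\leq C|D_z(U_0+U_1+U_2)|^2+C|D_zU_3|.$$
Insert \eqref{U012} and \eqref{U3} into \eqref{dyadic}. Using \eqref{diss} and the bound $\sum_KK^s\ind_{E_K}\leq C_s(1+|u|)^s$ for $s>0$, we find
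\begin{equation}\label{closing}
\E\int_0^T\|D_zu\|_r^r\,\dif t\leq C|z|^\alpha\Big(1+\|u_0\|_{r+1}^{r+1}+\E\int_0^T\!\!\int(1+|u|)^{r-\alpha}\dif x\,\dif t\Big).
\end{equation}
As $u$ has zero mean, Jensen's inequality gives $\|u\|_r^r\leq\int_{[0,1]^d}\|D_zu\|_r^r\,\dif z$. Integrate \eqref{closing} in $z$. The last term, which is finite, can then be absorbed by Young's inequality at the cost of $CT$. This bounds the first term in \eqref{avg}, and \eqref{closing} then bounds the second.
\end{proof}

\begin{theorem}\label{thm:d}
Let $d\geq1$.
\begin{itemize}
\item[(i)] For every $\nu\in[0,1]$, equation \eqref{eq} has a unique invariant measure $\mu_\nu$ on $X$. For all $u_0,\tilde u_0\in X$ we have $\|u(t)-\tilde u(t)\|_1\to0$ almost surely as $t\to\infty$.
\item[(ii)] For all $r<\infty$ and $0<s<1/(8p)$,
$$\sup_{\nu\in[0,1]}\int\big(\|u\|_r^r+\|u\|_{H^s}^2\big)\,\mu_\nu(\dif u)<\infty.$$
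Moreover $\mu_\nu\to\mu_0$ weakly as $\nu\to0$.
\item[(iii)] Under (N2) there are $C,\gamma>0$ such that for every $1$-Lipschitz function $\Phi:X\to[0,1]$ and every $u_0\in X\cap L^3$,
$$\sup_{\nu\in[0,1]}\Big|P_t^\nu\Phi(u_0)-\int\Phi\,\dif\mu_\nu\Big|\leq C\big(1+\|u_0\|_3^{3/2}\big)\,t^{-\gamma},\qquad t>0.$$
\end{itemize}
\end{theorem}

\begin{proof}
We first prove existence. Integrating \eqref{avg}, with $r=2$, against $|z|^{\alpha-d-2s}\dif z$ over $|z|\leq1$ bounds the time averages of $\E\|u\|_{H^s}^2$ for $2s<\alpha$. Thus, for bounded $u_0$, the time averages of the laws of $u(t)$ are tight in $X$. The Krylov--Bogoliubov argument with $u_0=0$ gives an invariant measure $\mu_\nu$. By lower semicontinuity it satisfies the bound in (ii).

We turn to synchronization. By the contraction property it suffices to consider bounded data. Let $\pi$ be a limit point of the time averages of the laws of $(u(t),\tilde u(t))$. It is invariant for the transition semigroup $\bar P_t$ of pairs of solutions driven by the same noise. Put $F(f,g)=\arctan\|f-g\|_1$. Since $\bar P_nF\leq F$, invariance implies that $\pi$-almost everywhere $\bar P_nF=F$ for all $n\in\mathbb N$. We show that this fails whenever $f\neq g$.

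Let $D=\|f-g\|_1>0$, and choose bounded $f_1,g_1\in X$ within distance $D/8$ of $f$ and $g$. For $w=0$, the solutions starting from $f_1$ and $g_1$ tend to zero in $L^1$. For $\nu>0$ this follows from the energy inequality. For $\nu=0$ it is the theorem of \cite{CPe}: bounded periodic entropy solutions converge to their mean if the sets $\{\xi:\tau+B'(\xi)\cdot n=0\}$ are null for all $(\tau,n)\neq0$. This condition follows from (H1).

Choose $n$ such that these two solutions are at distance less than $D/8$ on $[n-1,n]$. If $[w]_n$ is small enough, the solutions driven by $w$ stay uniformly bounded on $[0,n]$ by \eqref{sup}. By (F3) and (F1), their distance at time $n$ is then less than $D/4$. In view of \eqref{support}, the solutions starting from $f$ and $g$ are at distance at most $D/2$ at time $n$ with positive probability. Hence $\bar P_nF(f,g)<F(f,g)$.

It follows that $\pi$ is carried by the diagonal. Since $F(u(t),\tilde u(t))$ is nonincreasing,
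$$\E\lim_{t\to\infty}F(u(t),\tilde u(t))=\int F\,\dif\pi=0.$$
Consequently $P_t^\nu\Phi(u_0)\to\int\Phi\,\dif\mu_\nu$ for all $u_0\in X$ and all bounded Lipschitz $\Phi$. This proves (i).

To complete (ii), note that the measures $\mu_\nu$ are tight. Let $\mu$ be a limit point as $\nu\to0$, and let $\Phi$ be bounded and Lipschitz. The functions $T^{-1}\int_0^TP_t^\nu\Phi\,\dif t$ are uniformly Lipschitz and converge pointwise as $\nu\to0$. Therefore
$$\int\Phi\,\dif\mu=\frac1T\int_0^T\!\!\int P_t^0\Phi\,\dif\mu\,\dif t.$$
Letting $T\to\infty$ gives $\mu=\mu_0$.

It remains to prove (iii). Let $\nu>0$ and $T\geq2$, let $u_0,\tilde u_0\in X$ be bounded, and put $D=\|u_0-\tilde u_0\|_1$. Let $\rho_\varepsilon$ be a standard mollifier. We may assume $r_1\geq0$, and we choose
$$\kappa=\frac{\log T}{8T},\qquad\varepsilon^{-r_1-d/2}=T^{1/8}.$$
Let $\bar u$ start from $\tilde u_0$ and be driven by $W+\int_0^\cdot F\,\dif t$, where now
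$$F=\kappa\,\rho_\varepsilon*(u-\bar u).$$
An adapted solution of this feedback equation is obtained by Picard iteration from \eqref{L1}. The same estimate, used without its damping term, gives $\|u-\bar u\|_1\leq e^{\kappa T}D=T^{1/8}D$ on $[0,T]$. Hence, almost surely,
$$\int_0^T\|F\|_{H^{r_1}}^2\dif t\leq C\kappa^2T\varepsilon^{-2r_1-d}T^{1/4}D^2\leq C(\log T)^2T^{-1/2}D^2.$$
By (N2), Girsanov's theorem and Pinsker's inequality, the laws of the trajectories of $\bar u$ and $\tilde u$ on $[0,T]$ are at total variation distance at most
$$\eta=C(\log T)T^{-1/4}D.$$

Put $\omega(f)=\int_0^T\|f-\rho_\varepsilon*f\|_1\dif t$. Now \eqref{L1}, with the damping term, gives
$$\|u(T)-\bar u(T)\|_1\leq T^{-1/8}D+\kappa\,\omega(u)+\kappa\,\omega(\bar u).$$
Applying the total variation bound to $\Phi(\bar u(T))$ and to $\min\{1,\kappa\,\omega(\bar u)\}$, we get
$$|P_T^\nu\Phi(u_0)-P_T^\nu\Phi(\tilde u_0)|\leq2\eta+T^{-1/8}D+\kappa\,\E\omega(u)+\kappa\,\E\omega(\tilde u).$$
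By \eqref{avg} with $r=2$ and the Cauchy--Schwarz inequality,
$$\kappa\,\E\omega(u)\leq C(\log T)\,\varepsilon^{\alpha/2}\big(1+\|u_0\|_3^{3/2}\big),$$
and similarly for $\tilde u$. Since $\varepsilon$ is a negative power of $T$, there is $\gamma>0$ such that
$$|P_T^\nu\Phi(u_0)-P_T^\nu\Phi(\tilde u_0)|\leq CT^{-\gamma}\big(1+\|u_0\|_3^{3/2}+\|\tilde u_0\|_3^{3/2}\big).$$
This bound is trivial for $T<2$. It passes to $\nu=0$, first for almost every $T$ and then for every $T$ by continuity. It extends to data in $X\cap L^3$ by density. Integrating it with respect to $\mu_\nu(\dif\tilde u_0)$ and using (ii) proves (iii).
\end{proof}

\end{document}
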